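# Turaev–Viro modules of surface bundles detect pseudo-Anosov monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\phi$ be a mapping class of a closed surface of genus at least two. We show that if $\phi$ has a pseudo-Anosov piece, then it has infinite order in the $SU(2)$ and $SO(3)$ quantum representations for a set of levels of positive lower density in every arithmetic progression. At these levels a Galois conjugate of one of its eigenvalues is exponentially large. Thus the Turaev–Viro automorphisms of a closed surface bundle are all periodic exactly when its simplicial volume is zero. For $\phi$ in the Torelli group we also obtain all levels $r_0p^a$, where $r_0$ is suitably fixed and $p$ is any large prime. The proof compares different levels by means of state integrals, whose real critical points are fixed points in Teichmüller space.

## Introduction

Gilmer [G1] studied the Turaev–Viro automorphism $Z_p(M,\chi)$ which the theories $(V_p,Z_p)$ of [BHMV] attach to a closed 3-manifold and a class $\chi\in H^1(M)$. If $\chi$ comes from a fibration with fiber $\Sigma$, this is the action of the monodromy on $V_p(\Sigma)$. He proved that it is periodic when the monodromy is. His calculations also found periodicity for the figure eight knot, whose monodromy has infinite order, and he later proved it for all torus bundles [G2]. This raises the question of what periodicity of $Z_p(M,\chi)$ says about $M$.

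Let $\Sigma$ be closed, oriented and of genus $g\ge2$. Write $\rho_r(\phi)$ for the action of a mapping class on $V_{2r}(\Sigma)$; it is defined up to a root of unity. We call $r$ the level. If $\phi$ has no pseudo-Anosov piece, a power of $\phi$ is a multitwist, and every $\rho_r(\phi)$ has finite order. Andersen, Masbaum and Ueno [AMU] conjectured that otherwise $\rho_r(\phi)$ has infinite order for all large $r$.

The conjecture is proved in [AMU], [Sa] for the four-holed sphere and the one-holed torus, and in [EJ], [MS], [DK] for special classes on other surfaces with boundary. It would follow from the Chen–Yang volume conjecture [DK]. For closed surfaces the closest result is due to Detcherry [D], who treats the derived subgroup of the Johnson kernel at large prime levels.

We treat all mapping classes of all closed surfaces. Let $R_r(\phi)$ be the largest modulus of a Galois conjugate of an eigenvalue of $\rho_r(\phi)$.

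**Theorem A.** *Suppose $\phi$ has a pseudo-Anosov piece, and let $r_0\ge3$. There are $d\ge1$ and $\nu>0$ with the following property. For each $m\ge1$ and all sufficiently large $s$ prime to $2r_0$, at least one of the levels*
$$r=r_0+ms,\quad r_0+2ms,\quad\dots,\quad r_0+dms$$
*satisfies $R_r(\phi)\ge e^{\nu s}$. In particular, the levels at which $\rho_r(\phi)$ has infinite order have positive lower density in every arithmetic progression.*

For odd $r$ we have $V_{2r}\cong V_2'\otimes V_r$ [BHMV, (1.5)], and the action on $V_2'$ has finite image. So the theorem applies equally to the $SO(3)$ theories $V_r$.

**Theorem B.** *Suppose in addition that the eigenvalues of $\phi$ on $H_1(\Sigma)$ are roots of unity. There is an odd $r_0$ such that $\phi$ has infinite order at level $r_0p^a$ for every sufficiently large prime $p$ and every $a\ge1$.*

We do not obtain *all* large levels, so the conjecture in its original form is not proved here.

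In §1 we prove an inequality between the values of a sum of quantum factorials at different roots of unity. It requires a contour on which a dual integral is small, and §2 gives a criterion for such a contour to exist. In §3 we write traces of mapping classes as sums of this kind. In §4 we verify the criterion by hyperbolic geometry. Theorems A and B are proved in §5 and §6.

Several ideas are borrowed. That state integrals relate quantum invariants at different roots of unity belongs to the quantum modularity of Garoufalidis and Zagier [GZ]; see also [GK], [BD] and Wheeler's closed example [Wh]. The function $g$ of §1 is a form of the higher level dilogarithm of [AK]. That the $6j$-symbol quantizes a change of Fenchel–Nielsen coordinates is due to [NRS] and [TV]. Mapping tori were cut up along paths of pants decompositions by Agol [A].

## §1 An inequality for sums of quantum factorials

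Put $e(t)=e^{2\pi it}$, $t^-=\max(-t,0)$ and $(q)_k=\prod_{j=1}^k(1-q^j)$. We set $1/(q)_k=0$ for $k<0$. For a positive rational $x=r/s$ in lowest terms, $q^t$ means $e(-t/x)$.

A *factorial sum* is a function
$$\mathcal N(x)=\sum_{k\in\mathbb Z^N}\frac{q^{Q(k)+b\cdot k}}{\prod_{i=1}^n(q)_{k^{(i)}}},\qquad k^{(i)}=L_i(k)+n_i+a_ir .$$
Here $Q$ is an integral quadratic form with Hessian matrix $B$, the $L_i$ are nonzero integral linear forms, and $b,n_i,a_i$ are integral. The sum is over those $k$ with all $k^{(i)}\ge0$. We assume that this set is finite and that all $k^{(i)}\le r-1$ on it.

On $\Omega=\mathbb C\setminus\big((-\infty,0]\cup[1,\infty)\big)$ put
$$\Lambda(w)=\int_{1/2}^w\log(2\sin\pi t)\,dt,\qquad h(w)=\operatorname{Re}\Big(\Lambda(w)+\tfrac{\pi i}2(w-\tfrac12)^2\Big).$$
Thus $h$ is the real part of a primitive of $\log(1-e(w))$, and $h\to0$ as $\operatorname{Im}w\to+\infty$. The *height* of $\mathcal N$ at $\xi\in\mathbb C^N$ is
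$$H(\xi)=\sum_i h(\xi^{(i)})+2\pi\operatorname{Im}\big(Q(\xi)-b\cdot\xi\big),\qquad \xi^{(i)}=L_i(\xi)-n_i .$$

We say $\mathcal N$ is *descending* if the following hold.

1. There is $x^1\in\mathbb R^N$ at which all $\xi^{(i)}$ lie in $(0,1)$.
2. There is a contour $\Gamma=\{\eta(y)+iy:y\in\mathbb R^N\}$, with $\eta$ smooth and $\eta,d\eta$ bounded, on which the $\xi^{(i)}$ keep a positive distance from $\mathbb C\setminus\Omega$ and $H\le-v(1+|y|)$ for some $v>0$.

In this section $F$ is a finite linear combination of functions $q^t\mathcal N(x)$, with $t$ real and $\mathcal N$ descending.

**Theorem (1.1).** *There are $d\ge1$ and $v>0$ such that, for each integer $m\ge1$ and all sufficiently small rational $u>0$,*
$$|F(u)|\le e^{-v/u}\sum_{l=1}^d|F(u+lm)|.$$

This follows from a finiteness property of the translates of $F$.

**Proposition (1.2).** *There are $\delta_0,v>0$ and a function $Z:\mathbb Q_{>0}\to\mathbb C^d$ with the following property. For each integer $c\ge1$ there is a real-analytic map $f_c:\big(c,\,c/(1-\delta_0)\big)\to\mathbb C^d$ such that*
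$$F(x-c)=f_c(x)\cdot Z(x)$$
*for rational $x$ in this interval, and $|f_c(x)|\le e^{-v/(x-c)}$ for $x$ close to $c$.*

*Proof of (1.1).* Put $c_i=m(K+i)$ for $0\le i\le d$, with $K$ so large that $c_d<c_0/(1-\delta_0)$. Between these two numbers the $d+1$ vectors $f_{c_i}$ are dependent over the field of fractions of the analytic functions. Let $i$ be least such that $f_{c_0},\dots,f_{c_i}$ are dependent.

If $i=0$, then $F(u)=0$ for small $u$. Otherwise choose a nonzero $i\times i$ minor $D$ of $f_{c_0},\dots,f_{c_{i-1}}$. Cramer's rule gives $Df_{c_i}=\sum_{l<i}D_lf_{c_l}$, where each minor $D_l$ has a column taken from $f_{c_i}$. This identity continues analytically down to $x=c_i$.

The $f_{c_l}$ with $l<i$ are analytic at $c_i$. So at $x=c_i+u$, the function $|D|$ is bounded below by a power of $u$, while $D_l=O(e^{-v/u})$. Pair the identity with $Z(x)$ and decrease $v$. ∎

The rest of the section proves (1.2). By taking direct sums we may assume $F=\mathcal N$. Put $\delta=1-c/x$. The numerator of $x-c$ is $\tilde r=\delta r$, and the roots of unity belonging to $x$ and $x-c$ are
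$$q=e\big((\delta-1)/c\big),\qquad \tilde q=e\big((1-1/\delta)/c\big).$$

### The dilogarithm

We use Faddeev's function [F] in the form
$$E(w)=E(w;\delta)=\exp\Big(-\int_{\mathbb R+i0}\frac{e^{tw}\,dt}{t(1-e^t)(1-e^{\delta t})}\Big),\qquad 0<\operatorname{Re}w<1+\delta .$$
It continues meromorphically, with poles in $(-\infty,0]$. It satisfies
$$E(w+\delta)=(1-e(w))E(w),\qquad E(w+1)=(1-e(w/\delta))E(w),$$
and $|E(w)E(1+\delta-w)|=1$ for real $w$. These imply $|E(\delta)|=\delta^{1/2}$.

**Lemma (1.3).** *Let $w$ have bounded real part.*

(a) *If $w$ keeps a positive distance from $\mathbb C\setminus\Omega$, then $\delta\log|E(w+\delta/2)|=h(w)+O(\delta)$ uniformly as $\delta\to0$.*

(b) *Fix $\delta$. If $w$ keeps a positive distance from $(-\infty,0]$, then for complex $\lambda$ near $1$,*
$$\log|E(\lambda w;\lambda^2\delta)|\le2\pi(\operatorname{Im}w)^-\Big(\frac{\operatorname{Re}w-(1+\delta)/2}{\delta}+C|\lambda-1|\Big)+C.$$

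*Proof.* First let $\operatorname{Re}w$ lie in a compact subinterval of $(0,1)$ for (a), and of $(0,1+\delta)$ for (b). Move the $t$-contour to $\operatorname{Im}t=\pm1$, according to the sign of $\operatorname{Im}w$.

In (b), after the substitution $t\mapsto t/\lambda$, the new integral is bounded, and the residue at $t=0$ gives the stated term. In (a), the integrand differs from $e^{tw}/\big(\delta t^2(1-e^t)\big)$ by $O(\delta)\,|e^{tw}/(1-e^t)|$, and the latter expression $e^{tw}/\big(\delta t^2(1-e^t)\big)$ has an integral with real part $h(w)/\delta$.

Other real parts are reached by the first functional equation. In (a) this produces a midpoint Riemann sum for $\int\log(1-e(w))\,dw$, whose integrand has bounded second derivative. ∎

Let $\mathbb G=\mathbb Z/c\times\mathbb C$. For $k,m\in\mathbb Z$ and $p=(j,\xi)\in\mathbb G$ put
$$\langle k,m\rangle=(k-m,\;k\delta-m),\qquad z(p)=e\Big(\frac{\xi-j}c\Big),\qquad\tilde z(p)=e\Big(\frac{\xi/\delta-j}c\Big).$$
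Then $z\langle k,m\rangle=q^k$, $\tilde z\langle k,m\rangle=\tilde q^m$ and $\langle r,\tilde r\rangle=0$. Moreover $z(p)=q^k$ only if $p=\langle k,m\rangle$ for some $m$. Define
$$g(j,\xi)=g_0^{-1}\prod_{l=1}^cE\Big(\frac{\xi+l\delta}c+\operatorname{frac}\Big(-\frac{j+l}c\Big)\Big),$$
where $g_0$ is chosen so that $g(0)=1$. Pairing $l$ with $c-l$ shows that $|g_0|=\delta^{1/2}$. The function $g$ is holomorphic for $\xi\notin(-\infty,-\delta]$, and the functional equations give
$$g(p+\langle1,0\rangle)=(1-qz(p))\,g(p),\qquad g(p-\langle0,1\rangle)=(1-\tilde z(p))\,g(p).$$
Consequently
$$\frac{g\langle k,m\rangle}{(q)_k}=\frac1{(\tilde q)_m}\qquad\text{if }k\le r-1\text{ and }k\delta-m\ge0. \tag{1.4}$$

Let $\beta$ be a bounded integer, let $\xi$ be as in (1.3a), and let $\delta<\delta_0$, where $\delta_0$ is small independently of $c$. Then
$$c\delta\log|g(p+\langle\beta,0\rangle)|\le h(\xi)+C\delta|\operatorname{Im}\xi|+b_c(\delta). \tag{1.5}$$
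Here **$C$ is independent of $c$ and $\delta$**, and $b_c(\delta)\to0$ as $\delta\to0$. Indeed, summing (1.3b) over $l$ bounds the left side by
$$2\pi(\operatorname{Im}\xi)^-\big(\operatorname{Re}\xi-\tfrac12+(\beta+\tfrac12)\delta\big)+O_{c,\delta}(1),$$
while $h(\xi)=2\pi(\operatorname{Im}\xi)^-(\operatorname{Re}\xi-\frac12)+O(1)$. The assertion about $b_c$ follows from (1.3a), the relation $c\sum_{l=0}^{c-1}h((\xi+l)/c)=h(\xi)$, and the estimate $h(w+t)=h(w)+2\pi t(\operatorname{Im}w)^-+O(t)$ for small real $t$.

### A determinant of difference operators

For $p=(j,\xi)\in\mathbb G^N$ put $p^{(i)}=L_i(p)+\langle n_i,n_i\rangle$. For $\nu\in\mathbb Z_{\ge0}^n$ put
$$t_\nu(k)=\frac{q^{Q(k)}}{\prod_i(q)_{k^{(i)}-\nu_i}},\qquad G_\nu(p)=e\Big(\frac{Q(j)-Q(\xi)/\delta}c\Big)\prod_l\tilde z(p_l)^{b_l}\prod_ig\big(p^{(i)}-\langle\nu_i,0\rangle\big).$$
It is understood that $t_\nu(k)=0$ if some $k^{(i)}<\nu_i$. We have
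$$Q(k-m)-Q(k\delta-m)/\delta=(1-\delta)Q(k)+(1-1/\delta)Q(m).$$
So (1.4) shows that, for $k\delta-m$ near $x^1$,
$$t_0(k)\,G_0\langle k,m\rangle=\text{the term of index $m$ in }\mathcal N(x-c). \tag{1.6}$$

Put $P_\nu(k,p)=t_\nu(k)G_\nu(p)$ and $v_l=q^{k_l}/z(p_l)$. Let $\sigma_l$ be the shift $(k,p)\mapsto(k+e_l,\,p+\langle e_l,0\rangle)$. It commutes with $v_1,\dots,v_N$. Let $L_l^\pm\in\mathbb Z^n_{\ge0}$ be the positive and negative parts of the vector $(L_i(e_l))_i$. Directly from the definitions,
$$P_\nu-P_{\nu+e_i}=(v^{L_i}-1)\;z\big(p^{(i)}-\langle\nu_i,0\rangle\big)\,t_\nu G_{\nu+e_i}, \tag{1.7}$$
$$\sigma_lP_{\nu+L_l^+}=v^{Be_l}P_{\nu+L_l^-}. \tag{1.8}$$

Consider the commutative ring $\mathbb Q(v)[\sigma^{\pm1},S_1,\dots,S_n]$. Send it $\mathbb Q(v)$-linearly to meromorphic functions by $\operatorname{ev}(\sigma^\beta S^\nu)=\sigma^\beta P_\nu$. By (1.8), ev kills the ideal generated by the elements $\sigma_lS^{L_l^+}-v^{Be_l}S^{L_l^-}$. We calculate modulo this ideal.

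Put $D_i=(1-S_i)/(v^{L_i}-1)$. Call an integral polynomial in $v^{\pm1},\sigma^{\pm1},S,D$ *regular* if it has degree at most one in each $D_i$. Apply (1.7) to each factor separately. We find that ev of a regular element is a combination of terms
$$\sigma^\beta\big(v^\alpha z^{\alpha'}t_\nu G_{\nu'}\big) \tag{1.9}$$
with coefficients in $\mathbb Z[q^{\pm1}]$. In particular the denominators $v^{L_i}-1$ produce no poles.

Now
$$\sigma_l-1\equiv\sigma_l(1-S^{L_l^+})-v^{Be_l}(1-S^{L_l^-})+(v^{Be_l}-1).$$
Expand the first two brackets in terms of the elements $1-S_i=D_i(v^{L_i}-1)$. Then expand each $v^\alpha-1$ in terms of the elements $v_a-1$. This gives
$$\sigma_l-1\equiv\sum_aA_{la}(v_a-1),\qquad A=A'\operatorname{diag}(D_i)A''+A''',$$
where $A',A'',A'''$ do not involve $D$. Each $D_i$ enters through a matrix of rank at most one, so **every minor of $A$ is regular**. Let $\Delta_a$ be the leading principal minor of size $a$, with $\Delta_0=1$. If $C_l$ is the cofactor of $A_{la}$ in $\Delta_a$, then
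$$\sum_{l\le a}(\sigma_l-1)C_l\equiv\Delta_a(v_a-1)+\sum_{l>a}(\text{a minor of }A)\,(v_l-1). \tag{1.10}$$

### Residues and estimates

Perturb $x^1$ so that its coordinates are irrational. Fix $\varepsilon>0$, and multiply $\operatorname{ev}\Phi$ by the $\sigma$-invariant function $\exp\big(\varepsilon\sum_l(\xi_l-k_l\delta)^2\big)$. Let $I_a(\Phi)$ be the result of the following operations on this product.

- For $l\le a$, sum over $j_l$ and integrate upwards along $\operatorname{Re}\xi_l=x^1_l$.
- For $l>a$, sum over the points $p_l=\langle k_l,m_l\rangle$ with $x_l^1<\xi_l<x_l^1+\delta$.
- Sum over $k$.

The integrals converge, because the terms (1.9) grow at most exponentially in vertical strips. Only finitely many shifts occur, so for small $\delta_0$ we meet no pole of $g$.

Divide (1.10) by $v_a-1$ and apply $I_a$. The last sum vanishes, since $v_l=1$ for $l>a$. The terms with $l<a$ vanish by Cauchy's theorem. The term $l=a$ is the sum of the residues at $v_a=1$ in a strip of width $\delta$, and $C_a=\Delta_{a-1}$. As $dv_a/d\xi_a=-2\pi i/c$ at these points, $I_a(\Delta_a)=-c\,I_{a-1}(\Delta_{a-1})$. In $I_0$ each $m$ occurs with exactly one $k$. Hence (1.6) gives
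$$\mathcal N(x-c)=(-c)^{-N}\lim_{\varepsilon\to0}I_N(\Delta_N).$$

Deform the contour of $I_N$ to $\Gamma$ by linear interpolation of the real parts. The $\xi^{(i)}$ keep a positive distance from $\mathbb C\setminus\Omega$ during the deformation. By (1.5), each function $\Psi=z^{\alpha''}G_{\nu'}(p+\langle\beta,0\rangle)$ which occurs satisfies
$$c\delta\log|\Psi|\le-(v-C\delta)(1+|y|)+n\,b_c(\delta)\quad\text{on }\Gamma, \tag{1.11}$$
with $C$ independent of $c$. Take $\delta_0<v/2C$. We may then let $\varepsilon\to0$ under the integral, and each term (1.9) splits into a product
$$\Big(\sum_kq^{\alpha\cdot k}t_\nu(k+\beta)\Big)\Big(\sum_j\int_\Gamma\Psi\,d\xi\Big).$$
The first factors form a finite list of functions of $x$ which does not depend on $c$. This list is $Z(x)$. The second factors, with their coefficients, form $f_c(x)$. Since $c\delta\le x-c$, the required decay follows from (1.11).

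Finally fix $\delta_1<\delta_0$, put $\delta=\lambda^2\delta_1$, and integrate over $\lambda\Gamma$. The Gaussian $e(-Q(\xi)/c\delta)$ does not change. By (1.3b), our bound for the other factors changes by at most $Ce^{C|\lambda-1||y|}$. So the integrals are holomorphic in $\lambda$ near $1$. For real $\lambda$ they agree with the integrals over $\Gamma$. Thus $f_c$ is analytic, and (1.2) is proved. ∎

## §2 Taut sums

Put $\{k\}=q^{k/2}-q^{-k/2}$ and $[k]=\{k\}/\{1\}$. A *balanced sum* has the form
$$\sum_k\pm\,q^{Q^\circ(k)}\prod_i\big(\{k^{(i)}\}!\big)^{\pm1}.$$
Here $k$ runs over a lattice, $Q^\circ$ is a rational polynomial of degree at most two, the sign is periodic in $k$, and the $k^{(i)}$ are nonconstant integer-valued affine forms. None of these data depend on $r$. The range is given by $k^{(i)}\ge0$ for the denominators and $k^{(i)}\le r-1$ for the numerators. We assume that it is finite and that $0\le k^{(i)}\le r-1$ on it for all $i$.

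We have
$$\{k\}!=(-1)^kq^{-k(k+1)/4}(q)_k=r\,q^{k(k+1)/4}/(q)_{r-1-k}.$$
Split the lattice into cosets of a suitable sublattice. A balanced sum with $n_+$ numerators then becomes $r^{n_+}$ times a combination of functions $q^t\mathcal N$. Up to an affine change of variables, all these $\mathcal N$ have the same height. To write it, substitute $k=-\xi$, and put $\xi^{(i)}=-k^{(i)}$ for a denominator and $\xi^{(i)}=1+k^{(i)}$ for a numerator. The quadratic terms in $h$ cancel, leaving
$$H(\xi)=\sum_i\operatorname{Re}\Lambda(\xi^{(i)})+2\pi\operatorname{Im}Q^\circ(-\xi).$$

From now on write $\xi=x+iy/\pi$. Let $L_i$ be the linear part of $\xi^{(i)}$, and put $y_i=L_i(y)$. A *taut structure* consists of the following.

- A real point $x^1$ at which all $\xi^{(i)}\in(0,1)$.
- A real point $x^0$ at which each $\xi^{(i)}$ has a value $\alpha_i\in\{0,\frac12\}$. We call $i$ *singular* if $\alpha_i=0$.
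- Signs $\epsilon_i$ for the singular $i$, such that $2\pi\operatorname{Im}Q^\circ(-x^0-iy/\pi)=\frac12\sum\epsilon_iy_i$.

The *open chamber* is the set where all $\epsilon_iy_i>0$, and the *closed chamber* is the set where all $\epsilon_iy_i\ge0$. Let $\operatorname{Sh}$ and $\operatorname{Ch}$ be the odd primitives of $\log|2\sinh y|$ and $\log(2\cosh y)$. Let $Q_2^\circ$ be the quadratic part of $Q^\circ$, and $B^\circ$ its Hessian. The *phase* is
$$W(y)=\sum_{i\text{ singular}}\operatorname{Sh}(y_i)+\sum_{\text{other }i}\operatorname{Ch}(y_i)+2Q_2^\circ(y).$$
A *tropical critical point* is a point $y$ of the closed chamber such that
$$\sum_i(|y_i|-\mu_i)L_i+2B^\circ y=0$$
for some numbers $\mu_i\ge0$ which vanish unless $i$ is singular and $y_i=0$.

**Proposition (2.1).** *Suppose $W$ has no critical point in the open chamber and no nonzero tropical critical point. Then the sums $\mathcal N$ are descending.*

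*Proof.* Put
$$\mathcal G(\eta,y)=\sum_iL_i\log\big|2\sin\big(\pi\alpha_i+\pi L_i(\eta)+iy_i\big)\big|+2B^\circ y,$$
so that $\mathcal G(0,y)=\nabla W(y)$. We have $\operatorname{Re}\Lambda(\frac12+iy/\pi)=0$ and $\operatorname{Re}\Lambda(iy/\pi)=-|y|/2$. Therefore
$$H(x^0+t\eta+iy/\pi)=-\sum_{i\text{ singular}}(\epsilon_iy_i)^-+\int_0^t\eta\cdot\mathcal G(t'\eta,y)\,dt'. \tag{2.2}$$

Compactify $\mathbb R^N$ by the sphere of directions. For each point $y^*$ of the resulting ball we choose a vector $\eta^*$ with two properties.

(i) $L_i(\eta^*)>0$ for each $i$ in the set $I$ of singular indices with $y_i^*=0$.

(ii) If $y^*$ is in the closed chamber, there is $v>0$ such that $\eta^*\cdot\mathcal G(\eta',y)\le-v(1+|y|)$ for $y$ near $y^*$ and $\eta'$ small.

The vector $\eta_1=x^1-x^0$ always satisfies (i). We use it outside the closed chamber. We also use it at finite points of the closed chamber with $I\ne\emptyset$, since there the logarithms indexed by $I$ tend to $-\infty$. At a finite point of the open chamber we take $\eta^*=-\nabla W(y^*)$.

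Suppose $y^*$ is a direction in the closed chamber. By hypothesis $\sum|y_i^*|L_i+2B^\circ y^*$ is not in the cone spanned by the $L_i$ with $i\in I$. Separate it from this cone and add a small multiple of $\eta_1$. This gives a vector $\eta^*$ satisfying (i) and pairing negatively with it. Near $y^*$ the $i$th logarithm equals $|y_i|+O(1)$ for $i\notin I$, and is at most $|y_i|+O(1)$ for $i\in I$. So (ii) holds.

Choose a neighborhood of each $y^*$ whose closure misses those singular hyperplanes which do not contain $y^*$. If $y^*$ is outside the closed chamber, require the closure to miss the chamber too. Patch finitely many $\eta^*$ by a smooth partition of unity on the ball. We obtain a field $\eta(y)$ with $\eta$ and $d\eta$ bounded, such that $\eta\cdot\mathcal G(\eta',y)\le C(1+|y|)$ everywhere.

After decreasing $v$, at each $y$ either $\eta\cdot\mathcal G(\eta',y)\le-v(1+|y|)$ for all small $\eta'$, or $\sum(\epsilon_iy_i)^-\ge v(1+|y|)$. For small $t>0$, (2.2) gives the required bound for $H$ on the contour $x^0+t\eta(y)+iy/\pi$. By (i), the $\xi^{(i)}$ keep a positive distance from $\mathbb C\setminus\Omega$ there. ∎

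## §3 The trace of a mapping class

Let $Y\subset\Sigma$ be a connected essential subsurface, possibly $\Sigma$ itself. Let $\mathcal C$ be a multicurve which contains $\partial Y$ and cuts the rest of $\Sigma$ into pairs of pants. In §§3–4, $\psi$ is the product of a pseudo-Anosov class of $Y$ with one Dehn twist along each curve of $\mathcal C\setminus\partial Y$.

We use two standard facts [I]. A curve with finite $\psi$-orbit lies in $\mathcal C$. A measured lamination fixed by a nontrivial power of $\psi$ is supported on $\mathcal C$.

**Lemma (3.1).** *There are $k,L\ge1$ and pants decompositions $\mathcal P_j\supset\mathcal C$, $j\in\mathbb Z$, with the following properties. Consecutive ones differ by an elementary move, $\mathcal P_{j+L}=\psi^k\mathcal P_j$, and for every curve $\gamma$ the set $\{j:\gamma\in\mathcal P_j\}$ is an interval.*

*Proof.* Join a complete marking $\mu$ of $Y$ to $\psi^n\mu$ by a resolution of a hierarchy [MM, §§5–6]. This is a uniform quasi-geodesic in the marking graph. Successive base pants decompositions $\mathcal P_j$ are equal or differ by an elementary move, and they have the interval property [Mi, Lemma 5.16].

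Orbits of a pseudo-Anosov class are stable quasi-geodesics [Be]. So the path stays a bounded distance from the orbit of $\mu$. Hence $\mathcal P_j=\psi^{n_j}\mathcal R_j$, where the $\mathcal R_j$ lie in a finite set and $n_j$ is a coarsely increasing quasi-isometric function of $j$. All bounds are independent of $n$.

If $\mathcal P_i$ and $\mathcal P_j$ share a curve not in $\mathcal C$, then $|n_i-n_j|\le C$. Choose $w$ such that $j-i\ge w$ implies $n_j-n_i>C$. For large $n$, some pattern $(\mathcal R_{i+l},\,n_{i+l}-n_i)_{0\le l\le2w}$ occurs twice, at least $w$ steps apart. Repeat the intervening segment periodically.

Every stretch of $2w$ steps in the new path is a translate of a stretch of the old one. Any gap of length at least $w$ is a sum of gaps with lengths in $[w,2w]$. Thus terms at least $w$ steps apart share only $\mathcal C$, and the interval property persists. Delete repetitions. ∎

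We may replace $k$ by any multiple.

Draw on $\Sigma$ a trivalent graph dual to a pants decomposition. Its admissible colorings give a basis of $V_{2r}(\Sigma)$ [BHMV]. Here $q=A^4$. For the moment take $A=e(-1/4r)$, so that $[1],\dots,[r-1]$ are positive. Divide each basis vector by the square root of the modulus of its Hermitian square. Put
$$\Delta(a,b,c)^2=\frac{[\frac{a+b-c}2]!\,[\frac{b+c-a}2]!\,[\frac{c+a-b}2]!}{[\frac{a+b+c}2+1]!}.$$

We need three changes of basis. We give their entries up to periodic signs and factors independent of the colors. The latter are products of roots of unity and powers of $\{1\}$ and $\sqrt{2r}$. In §§3–4, $s$ and $t$ denote the colors, and later the half-lengths, of the curves removed and created by a move.

**(T)** Changing the dual graph multiplies a basis vector by $\prod_eq^{n_ec_e(c_e+2)/4}$. Here $c_e$ is the color of the curve $e$, and $n_e\in\frac12\mathbb Z$ is the number of turns along it.

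**(F)** Suppose a curve separating $a,b$ from $c,d$ in a four-holed sphere is replaced by one separating $a,d$ from $b,c$. Put
$$2(T_1,T_2,T_3,T_4)=(a+b+s,\;c+d+s,\;a+d+t,\;b+c+t),$$
$$2(U_0,U_1,U_2,U_3)=(0,\;a+b+c+d,\;a+c+s+t,\;b+d+s+t).$$
By [MV] the entry is
$$\sqrt{[s+1][t+1]}\;\Delta(a,b,s)\Delta(c,d,s)\Delta(a,d,t)\Delta(b,c,t)\sum_z\frac{(-1)^z\{z+1\}!}{\prod_i\{z-T_i\}!\prod_{j\ge1}\{U_j-z\}!}.$$

**(S)** Consider the move in a one-holed torus with boundary color $2c$. The entry is
$$q^{\kappa c(c+1)}\sqrt{[s+1][t+1]}\;\frac{\Delta(s,s,2c)}{\Delta(t,t,2c)}\sum_z\frac{\{c+z\}!\,\{s-z\}!}{\{c\}!\,\{z\}!\,\{s-c-z\}!}\,q^{(s-c-2z)(t+1)/2},\qquad\kappa=\pm\tfrac14 .$$

To derive (S), let $e_s$ be the lollipop with loop color $s$. Its Hermitian square $N_s$ has modulus $[s-c]![s+c+1]![c]!^2/([2c]![s]![s+1]!)$. The entry is $\langle e_s,e_t\rangle/\sqrt{|N_sN_t|}$, where $\langle\,,\rangle$ is the Hopf pairing. Adding a core circle acts by
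$$e_s\mapsto e_{s+1}+\frac{[s-c][s+c+1]}{[s][s+1]}\,e_{s-1}.$$
This is the recurrence of the monic $q$-ultraspherical polynomials $p_n$ with parameter $q^{c+1}$. With $\lambda_t=-q^{(t+1)/2}-q^{-(t+1)/2}$, it follows that
$$\langle e_s,e_t\rangle=p_{s-c}(\lambda_t)\,p_{t-c}(\lambda_c)\,\langle e_c,e_c\rangle .$$
Now substitute the formulas [GR, §7.4]
$$p_{s-c}(X+X^{-1})=\frac{[s-c]!}{[s]![c]!}\sum_z\frac{[c+z]![s-z]!}{[z]![s-c-z]!}X^{s-c-2z},\qquad p_{t-c}(\lambda_c)=\pm\frac{[t+c+1]![c]!}{[2c+1]![t]!},$$
and $\langle e_c,e_c\rangle=\pm q^{\kappa c(c+1)}[2c+1]\{c\}!$ [GM, Theorem 2.2]. The last is an identity of Laurent polynomials, since it is proved there at infinitely many roots of unity.

Apart from $q^{\kappa c(c+1)}$ and a constant, the matrix of (S) is real, symmetric and orthogonal. Hence **four successive moves (S) form a move (T) with $4\kappa$ turns along the boundary**.

Realize one period of the path (3.1) by such moves, ending with the $\psi^k$-image of the first graph. Multiply the matrices and take the trace. There is one summation variable for each $\psi^k$-orbit of curves in the path, and one variable $z$ for each move (F) or (S).

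A curve not in $\mathcal C$ is created once and removed once, so it contributes $[c_e+1]$. Likewise the factors $\Delta^{\pm1}$ occur in pairs. Impose the admissibility conditions by inserting $\{l\}!/\{l\}!$ for each argument $l$ of a factorial in the $\Delta$ of each pair of pants. Finally expand
$$\{c_e+1\}=-\sum_{\epsilon_e=\pm1}\epsilon_e\,q^{-\epsilon_e(c_e+1)/2}.$$
We obtain a sum $F=\sum_\epsilon F_\epsilon$ of balanced sums, all with the same factorials. Each term is a rational function of $A$. Applying $A\mapsto A^{n}$, we conclude:

**Proposition (3.2).** *If $n>0$ is prime to $2r$, then $F(r/n)$ is a Galois conjugate of $\operatorname{Trace}\rho_r(\psi^k)$, multiplied by a factor whose modulus lies between $r^{-C}$ and $r^C$.* ∎

We now give $F_\epsilon$ a taut structure. For every color variable put $x^0=x^1=1$. The factorials which do not involve an index $z$ then have $\alpha_i=\frac12$, and the factors (T) contribute nothing to $\operatorname{Im}Q^\circ$. The factor $q^{-\epsilon_e(c_e+1)/2}$ contributes $\epsilon_ey_e$ to $2\pi\operatorname{Im}Q^\circ$. Assign half of this to the move which creates $e$, and half to the move which removes it.

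For the indices $z$ use the following table. From here on each variable also denotes its own $y$-coordinate.

| Move | $x^1_z$ | $x_z^0$ | The forms $\epsilon_s\epsilon_iy_i$ for singular $i$ |
|---|---|---|---|
| (F), $\epsilon_t=\epsilon_s$ | $7/4$ | $2$ | $z-U_0,\ z-U_1,\ U_2-z,\ U_3-z$ |
| (F), $\epsilon_t=-\epsilon_s$ | $7/4$ | $3/2$ | $T_1-z,\ T_2-z,\ z-T_3,\ z-T_4$ |
| (S), $\epsilon_t=-1$ | $1/4$ | $0$ | $z,\ s-z$ |
| (S), $\epsilon_t=1$ | $1/4$ | $1/2$ | $s-c-z,\ c+z$ |

The forms in the four rows add up to $s+t$, $s-t$, $s$ and $s$. In the last two rows the factor $q^{(s-c-2z)(t+1)/2}$ contributes $-\epsilon_tt/2$, which cancels the half assigned to $t$. So this is a taut structure.

The phase is a sum over the moves. A move (T) contributes $\frac12\sum n_ey_e^2$. A move (S) contributes $\frac12\kappa(2c)^2$ and a remaining part. This remaining part, and the phase of (F), can be brought to the *normal forms*
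$$W_F=\sum_j\operatorname{Sh}(U_j-z)+\sum_i\operatorname{Ch}(z-T_i)-\tfrac12\sum_{i,j}\operatorname{Ch}(U_j-T_i),\qquad U_0,U_1<z<U_2,U_3,$$
$$\begin{aligned}W_S={}&\operatorname{Sh}(z)-\operatorname{Sh}(s-z)+\operatorname{Ch}(s-c-z)-\operatorname{Ch}(c+z)+\operatorname{Ch}(c)-(s-c-2z)t\\&+\tfrac12\big(\operatorname{Ch}(s+c)-\operatorname{Ch}(s-c)+\operatorname{Ch}(t-c)-\operatorname{Ch}(t+c)\big),\qquad 0<z<s.\end{aligned}$$
We allow an overall sign, sign changes of the lengths, and a substitution for $z$, as follows.

- The second row is reduced to the first by replacing $z$ with $z-T_4$ and negating $b,c,t$.
- In the third row we negate $t$.
- In the fourth row we replace $z$ with $s-c-z$.
- If $\epsilon_s=-1$, we negate all variables for (F), and $s,c,z$ for (S).

In every case the variables $s,t$ of the normal form are the original $\epsilon_ss,\epsilon_tt$.

## §4 Fenchel–Nielsen coordinates

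A dual graph determines Fenchel–Nielsen coordinates. Let $y_e$ be half the length of $e$ and $\theta_e$ half its twist. We allow negative lengths, with the convention that $(-y_e,-\theta_e)$ and $(y_e,\theta_e)$ describe the same structure. Choose the sign of the twists so that (T) acts by $\theta_e\mapsto\theta_e+n_ey_e$.

Okai's formulas [O] give the length of the new curve in a move. For (F), put
$$P_\pm=\big(\cosh s+\cosh(a\pm b)\big)\big(\cosh s+\cosh(c\pm d)\big),$$
$$K=\cosh a\cosh d+\cosh b\cosh c+\cosh s\,(\cosh a\cosh c+\cosh b\cosh d).$$
Then
$$\begin{aligned}\text{(F)}\qquad&\sinh^2s\,\cosh t=K+\sqrt{P_+P_-}\,\cosh2\theta_s,\\ \text{(S)}\qquad&|\sinh s|\cosh t=\sqrt{\cosh(s+c)\cosh(s-c)}\,\cosh\theta_s .\end{aligned} \tag{4.1}$$

**Lemma (4.2).** *Let $W$ be the phase of a move* (F) *or* (S). *Suppose $\partial_zW=0$ at a point of its open chamber. Then $\epsilon_ss>0$ and $\epsilon_tt>0$. A hyperbolic structure with old coordinates $(s,-\partial_sW)$ and $(y_e,\theta_e)$ has new coordinates $(t,\partial_tW)$ and $(y_e,\theta_e+\partial_eW)$.*

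A curve with $y_e=0$ is treated as a cusp, and its twist is ignored.

*Proof.* We first remove the term $\frac12\kappa y_e^2$ from (S). At $\theta_s=0$ the curves $s$ and $t$ are perpendicular. By symmetry the move then changes the boundary twist by a constant multiple of $y_e$. Iterating four times shows that the constant is $\kappa$. After subtracting this, both changes of coordinates commute with negating all twists, as one sees by reflecting the subsurface. So it suffices to treat the normal forms. We cut the subsurface out, so that its boundary lengths are independent variables.

*Step 1: (4.1) holds with $\theta_s=-\partial_sW$.*

For $W_F$, put $\mathsf c_i=2\cosh(z-T_i)$, $\mathsf s_j=2|\sinh(z-U_j)|$ and $w=2z-U_1$. The critical equation says
$$u:=\frac{\mathsf s_2\mathsf s_3}{\mathsf c_1\mathsf c_2}=\frac{\mathsf c_3\mathsf c_4}{\mathsf s_0\mathsf s_1},\qquad\text{and we have}\quad e^{2\partial_sW}=u\sqrt{P_+/P_-}.$$
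Since $e^{|w-s|+|w-t|}<\prod\mathsf c_i=\prod\mathsf s_j<e^{s+t}$, both $s$ and $t$ are positive. Let $\beta_0,\dots,\beta_3$ be the hyperbolic cosines of
$$\tfrac12(a+b+c+d),\quad\tfrac12(a+b-c-d),\quad\tfrac12(a+d-b-c),\quad\tfrac12(a+c-b-d).$$
Put $f(x)=\cosh(x-t)-u\cosh x$. The two expressions for $u$ become $f(w-s)=\beta_3+u\beta_1$ and $f(w)=-\beta_2-u\beta_0$. As $f''=f$,
$$f(w)^2+f(w-s)^2-2f(w)f(w-s)\cosh s=-\sinh^2s\,(1+u^2-2u\cosh t).$$
Expanding gives $uP_++P_-/u=2(\sinh^2s\cosh t-K)$, which is (4.1).

For $W_S$, the critical equation says
$$u:=\frac{e^{-t}\cosh(s-c-z)}{\sinh(s-z)}=\frac{e^t\sinh z}{\cosh(c+z)},\qquad\text{and we have}\quad e^{\partial_sW}=u\sqrt{\frac{\cosh(s+c)}{\cosh(s-c)}}.$$
It forces $t>0$. With $\varrho=\sinh(s-z)/\sinh z$, the addition formulas give
$$e^t\sinh s=u\big(\cosh(s+c)+\varrho\cosh c\big)=u^{-1}\big(\cosh(s-c)+\varrho^{-1}\cosh c\big).$$
Eliminating $\varrho$ gives $u\cosh(s+c)+u^{-1}\cosh(s-c)=2\sinh s\cosh t$, which is (4.1).

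*Step 2: the critical points come in pairs with opposite $dW$.*

Write the critical equation as $\Pi(z)=0$, where
$$\Pi=\prod_i2\cosh(z-T_i)-\prod_j2\sinh(z-U_j)\quad\text{or}\quad\Pi=\cosh(s-c-z)\cosh(c+z)-e^{2t}\sinh z\sinh(s-z).$$
In both cases $\Pi$ is a constant plus a positive combination of $e^{2z}$ and $e^{-2z}$. It is positive at both ends of the chamber. So $\Pi=\alpha\sinh(z-z_+)\sinh(z-z_-)$ with $\alpha>0$, and both roots lie in the chamber. We claim that
$$dW(z_+)+dW(z_-)=0. \tag{4.3}$$

For $W_F$, evaluate $\Pi$ at $U_j$ and at $T_i+\pi i/2$. This gives
$$\alpha\prod_\pm\sinh(U_j-z_\pm)=\prod_i2\cosh(U_j-T_i),\qquad\alpha\prod_\pm\cosh(z_\pm-T_i)=\prod_j2\cosh(U_j-T_i).$$
Since $\sum U_j=\sum T_i$, the terms in $\log\alpha$ cancel, and (4.3) follows.

For $W_S$, the extreme coefficients of $\Pi$ give
$$\alpha^2=4e^{2t}\cosh(t+c)\cosh(t-c),\qquad e^{2(z_++z_-)}=e^{2(s-c)}\frac{\cosh(t+c)}{\cosh(t-c)}.$$
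Evaluate $\Pi$ at $0$, $s$, $-c+\pi i/2$ and $s-c+\pi i/2$. The products over $z_\pm$ of $\sinh z$, $\sinh(s-z)$, $\cosh(c+z)$ and $\cosh(s-c-z)$ are found to be $\alpha^{-1}\cosh c$ times, respectively,
$$\cosh(s-c),\qquad\cosh(s+c),\qquad e^{2t}\cosh(s+c),\qquad e^{2t}\cosh(s-c).$$
Substitution in $\partial_sW$, $\partial_tW$ and $\partial_cW$ gives (4.3).

*Step 3: the remaining coordinates.*

By Step 1, each critical point determines a hyperbolic structure in which the new curve has half-length $t$. Let $\theta_t$ and $\theta_e'$ be its new twists. By Wolpert's formula [Wo], the form
$$\omega=\theta_t\,dt-\theta_s\,ds+\sum_e(\theta'_e-\theta_e)\,dy_e$$
is closed. Where $z_+\ne z_-$, we thus obtain two closed forms $D_\pm=(dW-\omega)(z_\pm)$ in the length variables. They have no $ds$ term, so their coefficients are locally independent of $s$. By (4.3) and reflection, $D_+=-D_-$.

Now decrease $s$, keeping the other lengths fixed. The roots cannot reach the ends of the chamber, and they do not exist at $s=0$. So they merge. By continuity $D_+=D_-$, and therefore $D_\pm=0$. ∎

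**Lemma (4.4).** *Let $y$ lie in the closed chamber of a move and satisfy the tropical equation for $z$, with numbers $\mu_i$. For large $n$, prescribe boundary lengths $ny_e+O(1)$. Then there is a point $ny+O(1)$ of the open chamber, with these boundary lengths, at which $\partial_zW=0$ and the $i$th logarithm in $\nabla W$ equals $n(|y_i|-\mu_i)+O(1)$ for every $i$.*

*Proof.* For $W_S$, choose $z$ and $s-z$ to give the required logarithms, and define $t$ by the critical equation.

For $W_F$, the tropical equation is $\sum_i|z-T_i|+\sum_j\mu_j=s+t$. If $z=U_0=U_1$ or $z=U_2=U_3$, then $\sum_i|z-T_i|\ge s+t$, so all $\mu_j=0$. Thus when $\mu_j>0$, the point $U_j$ is strictly nearer to $z$ than the other $U$ on the same side.

Scale $s-t$ by $n$. By choosing $z$ and $s+t$, we may prescribe the distances from $z$ to the two ends of the chamber. Take the distance to be $e^{-n\mu_j}$ at an end with $\mu_j>0$. At any other end, take $1$ plus $n$ times the tropical distance. All logarithms now have the required values, and $\partial_zW=O(1)$.

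If some $\mu_j>0$, multiply the corresponding distance by a bounded factor to make $\partial_zW=0$. Otherwise move in the direction $(z,s,t)=(1,2,2)$. This fixes every $z-T_i$ and increases every $\log\mathsf s_j$ at rate at least one. Their sum tends to $-\infty$ at the boundary of the chamber. So we reach a solution after a bounded change of the variables and of each logarithm. ∎

**Proposition (4.5).** *The phase of $F_\epsilon$ has no critical point in the open chamber and no nonzero tropical critical point.*

*Proof.* Given a critical point, define twists along the path. When a curve is created, give it the twist $\partial_tW$ of that move. At each later move add $\partial_eW$. The critical equation for this curve says that its twist equals $-\partial_sW$ when it is removed. Give the curves of $\mathcal C$ the initial twist $0$; their critical equations say that their twists are periodic.

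By (4.2), all these coordinates describe a single hyperbolic structure on $Y$, with geodesic boundary or cusps. They are periodic, so $\psi^k$ fixes this structure. This is impossible, as $\psi|_Y$ is pseudo-Anosov.

Given a tropical critical point, define twists in the same way, replacing each logarithm by $|y_i|-\mu_i$. Apply (4.4) to the move from $\mathcal P_{j-1}$ to $\mathcal P_j$. Give each curve which is not moved a half-length $ny_e+O(1)$ of modulus at least one, and the half-twist $n\theta_e$. By (4.2) we obtain hyperbolic structures $X_{j,n}$ on $\Sigma$ whose coordinates, both before and after the move, are $n(y,\theta)+O(1)$.

For a pants curve $e$, let $e'$ be a dual curve and let $e''$ be the image of $e'$ under the Dehn twist along $e$. By (4.1), $|s|\ge e^{-Cn}$, and then all the curves $e,e',e''$ have length $O(n)$. They fill $\Sigma$. By Thurston's compactness theorem [FLP], we may pass to a subsequence along which $\frac1n\operatorname{length}_{X_{j,n}}$ converges to $i(\lambda_j,\cdot)$. Here $\lambda_j$ is a measured lamination, possibly zero. We make these choices periodically, so that $\lambda_{j+L}=\psi^k\lambda_j$.

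Both $\lambda_j$ and $\lambda_{j+1}$ have intersection number $2|y_e|$ with each $e\in\mathcal P_j$. If $y_e\ne0$, they also have the same intersection numbers with $e'$ and $e''$, because all terms of (4.1) are positive. These numbers determine the Dehn–Thurston twist coordinate at $e$ [FLP, Exposé 6]. Therefore $\lambda_j$ and $\lambda_{j+1}$ differ only in the weights of closed leaves belonging to $\mathcal P_j$.

The part of $\lambda_j$ without closed leaves is thus independent of $j$. It is fixed by $\psi^k$, so it is zero.

Let $\gamma\notin\mathcal C$ be a curve. By the interval property, its weight in $\lambda_j$ is constant up to and including the move which creates it. Its weight is also constant from the move which removes it onwards. If $\gamma$ never occurs in the path, its weight is constant throughout. Each of these constants is zero, since otherwise $\lambda_0$ would contain infinitely many distinct translates of $\gamma$.

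Hence $\lambda_j$ is supported on $\mathcal P_{j-1}\cap\mathcal P_j$, and all $y_e$ vanish. The closed chamber of each move then forces $z=0$. ∎

## §5 Periodicity of the Turaev–Viro automorphism

*Proof of Theorem A.* Some power of $\phi$ is $\phi^n=\phi_1\phi_2$, where $\phi_1$ is pseudo-Anosov on a subsurface $Y$ and $\phi_2$ is supported in the complement. Define $\psi$ from $\phi_1$ as in §3.

Split $V_{2r}(\Sigma)$ along $\partial Y$. On each summand $\phi^n$ acts by a tensor product. The determinant of the second factor is a root of unity, so its spectral radius is at least one in every complex embedding. The twists which distinguish $\psi$ from $\phi_1$ commute with $\phi_1$ and act with finite order. Thus
$$R_r(\phi)^n\ge R_r(\phi_1)=R_r(\psi).$$

An invertible matrix has a positive power with nonzero trace. So we may choose $k$ in (3.1) with $\operatorname{Trace}\rho_{r_0}(\psi^k)\ne0$. By (3.2), $|F(r_0/s)|$ is bounded below by a positive constant as $s$ runs over the integers prime to $2r_0$.

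By (4.5) and (2.1), Theorem (1.1) applies to $F/r^{n_+}$. Take $u=r_0/s$, so that $u+lm=(r_0+lms)/s$. For large $s$, one of the levels $r=r_0+lms$ with $1\le l\le d$ satisfies
$$|F(r/s)|\ge C^{-1}e^{vs/r_0}.$$
Here $s$ is prime to $2r$, and $\dim V_{2r}(\Sigma)\le r^{3g-3}$. So (3.2) also gives $|F(r/s)|\le r^{C}R_r(\psi)^k$. The theorem follows, with $\nu=v/(2r_0kn)$. For the assertion about density, note that each level arises from at most $d$ values of $s$. ∎

We can now complete Gilmer's periodicity result [G1, (3.10)] to a characterization.

**Corollary (5.1).** *Let $M$ be a closed oriented 3-manifold, and let $\chi$ be the class of a fibration with connected fiber of genus at least two. The following are equivalent.*

1. *$M$ has simplicial volume zero.*
2. *$Z_p(M,\chi)$ is periodic for every $p\ge3$.*
3. *For every $p\ge3$ and every complex embedding of the coefficients, the quantum invariants of the finite cyclic covers of $(M,\chi)$ form a bounded sequence.*

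*Proof.* By Thurston's hyperbolization theorem, (1) says that the monodromy has no pseudo-Anosov piece. This implies (2). The invariants in (3) are, up to roots of unity, the traces of the powers of $Z_p(M,\chi)$ [G1, (1.7)]. So (2) implies (3). If (1) fails, Theorem A gives an eigenvalue of modulus greater than one in some embedding, and then these traces are unbounded. ∎

In particular, let $K$ be a fibered knot of genus at least two. Then all $Z_p(K)$ are periodic if and only if zero framed surgery along $K$ is a graph manifold.

## §6 Multiplying the level by a prime

In this section we use the theories $V_r$ with $r$ odd, so that $A=A_r$ is a primitive $2r$th root of unity. Theorem B follows from Theorem A and the next result.

**Theorem (6.1).** *Suppose the eigenvalues of $\phi$ on $H_1(\Sigma)$ are roots of unity, and that $\phi$ has infinite order on $V_{r_0}(\Sigma)$. Then $\phi$ has infinite order on $V_r(\Sigma)$ for $r=r_0p^a$, for all large primes $p$ and all $a\ge1$.*

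*Proof.* After passing to a power, $\phi$ is unipotent on $H_1(\Sigma)$. Let $\mathcal K$ be the Kauffman skein algebra of $\Sigma$ over $\mathbb Z[A^{\pm1}]$. Its image $\mathcal O_r$ in $\operatorname{End}V_r(\Sigma)$ spans the whole matrix algebra over the field of fractions. Multicurves act with integral eigenvalues, so the trace form is integral on $\mathcal O_r$. Thus $\mathcal O_r$ is a lattice over $\mathbb Z[A_r]$, on which $\phi$ acts by conjugation.

Write $A_r=A_{r_0}\zeta$, with $\zeta$ of order $p^a$. Let $\mathbb F$ be the residue field of a prime of $\mathbb Z[A_r]$ over $p$. Then $A_r=A_{r_0}$ in $\mathbb F$. We make two claims for large $p$.

*Claim 1. $\mathcal O_{r_0}\otimes\mathbb F$ is a $\phi$-equivariant quotient of $\mathcal O_r\otimes\mathbb F$.*

View $\Sigma$ as a Heegaard surface of $S^3$. In each of the two handlebodies, choose links which give a basis at level $r_0$. Taking brackets with these links embeds $\mathcal O_{r_0}$ with finite index in a free $\mathbb Z[A_{r_0}]$-module. If $x\in\mathcal K$ vanishes in $\mathcal O_r$, these brackets vanish at $A_r$, and hence in $\mathbb F$. So $x$ vanishes in $\mathcal O_{r_0}\otimes\mathbb F$ whenever $p$ does not divide the index.

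*Claim 2. The number of distinct eigenvalues of $\phi$ on $\mathcal O_r\otimes\mathbb F$ is at most a constant $D$, independent of $p$ and $a$.*

Let $\mathcal K_0=\mathcal K\otimes\mathbb Z[A_{r_0}]$. Threading by the Chebyshev polynomial $T_{r_0}$ maps the skein algebra at $A=-1$ equivariantly into the center of $\mathcal K_0$ [BW]. Let $\mathfrak m$ be the ideal of the trivial character in the former algebra. It is generated by finitely many elements $\gamma+2$, with $\gamma$ a simple curve [Bu]. On $V_r$ the eigenvalues of $T_{r_0}(\gamma)+2$ have the form $2-A_r^{2jr_0}-A_r^{-2jr_0}$, and these vanish in $\mathbb F$. So $\mathfrak m$ acts nilpotently on $\mathcal O_r\otimes\mathbb F$. The graded pieces of the $\mathfrak m$-adic filtration are quotients of
$$(\mathfrak m/\mathfrak m^2)^{\otimes i}\otimes(\mathcal K_0/\mathfrak m\mathcal K_0)\otimes\mathbb F.$$

In characteristic zero, $\mathcal K_0/\mathfrak m\mathcal K_0$ has a finite dimension $D$ [FKL]. Moreover $\phi$ is unipotent on $\mathfrak m/\mathfrak m^2$. To see this, recall that the skein algebra at $-1$ is the ring of invariant functions on the $SL_2$ representation scheme [PS]. By reductivity, $\mathfrak m/\mathfrak m^2$ is a subquotient of the functions on a finite order neighborhood of the trivial representation. The tangent space there is $H^1(\Sigma)\otimes\mathfrak{sl}_2$, on which $\phi$ is unipotent. Since the algebras are finitely generated, both statements persist modulo all large primes. This proves Claim 2.

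Now suppose $\phi$ has finite order on $V_r(\Sigma)$. Consider an eigenvalue on $\mathcal O_r$ of order $np^b$, with $p\nmid n$. Its conjugates over $\mathbb Q(A_r)$ are also eigenvalues. They have at least $\varphi(n)/\varphi(2r_0)$ distinct reductions, where $\varphi$ is Euler's function. By Claim 2, $n$ divides an integer $N$ independent of $p$ and $a$. By Claim 1, $\phi^N$ is unipotent on $\mathcal O_{r_0}\otimes\mathbb F$.

On $V_{r_0}(\Sigma)$ the class $\phi$ is unitary in a suitable embedding, and it has infinite projective order. So it has an eigenvalue $\mu$ on $\mathcal O_{r_0}$ which is not a root of unity. We have shown that $p$ divides the norm of the nonzero algebraic integer $\mu^N-1$. This leaves only finitely many $p$. ∎

## §7 Afterword

Theorem (1.1) finds a large trace among $d$ levels, but does not say at which one. This is why the argument stops short of all large levels. Reaching them by this method would require excluding cancellation in the traces at a prescribed level.

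We used only the absence of real and tropical critical points. We expect that the contour of §2 can be pushed down to the complex critical point given by the hyperbolic structure of the mapping torus, so that the best constant in (1.1) is governed by its volume. We have not proved this.
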